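\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\rev}{\overline{\mathcal{F}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\SW}{\mathit{SW}}

\title{Reversing a foliation creates a torus leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
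We show that on a closed oriented three-manifold other than the three-torus, every deformation of a $C^2$ foliation to the same foliation with the opposite orientation passes through a foliation with a torus leaf. Consequently, every taut foliation of an integer homology sphere is homotopic to its reverse through plane fields but not through taut foliations. The same failure of connectedness occurs on infinitely many hyperbolic three-manifolds. The proof is a parity argument using the Pin(2)-symmetry of the Seiberg--Witten equations. It also shows that the boundary of an exact symplectic filling is connected whenever its contact structure is isotopic to its conjugate.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Codimension one foliations of three-manifolds are flexible when Reeb components are allowed. For instance, two smooth foliations with homotopic tangent plane fields can be joined by a path of $C^1$ foliations \cite{EB}. It is much harder to decide when two \emph{taut} foliations can be joined through taut foliations. The most basic pair to consider consists of an oriented foliation $\fol$ and its reverse $\rev$, which has the same leaves with the opposite orientation. If the Euler class $e(\fol)$ vanishes, then rotating the planes about a nowhere zero tangent vector field gives a homotopy of plane fields from $\fol$ to $\rev$. Sometimes one can do this through taut foliations, as with linear foliations of $T^3$.

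Vogel \cite{Vogel} and Bowden \cite{Bowden} found the first taut foliations that are homotopic as plane fields but not through taut foliations. In particular, Vogel showed that a certain taut foliation of the Brieskorn sphere $\Sigma(2,3,11)$ cannot be joined to its reverse through foliations without torus leaves. The examples we know of in these papers are Seifert fibered, and they rely on detailed knowledge of the contact structures on such manifolds. This leaves the problem of deciding which foliations can be reversed in this way, and whether the failure of connectedness persists on hyperbolic manifolds. We know of no earlier general result on either question.

We solve the reversal problem for all three-manifolds. Throughout, $Y$ is a closed, connected, oriented three-manifold, and foliations are oriented and of class $C^2$. A \emph{path} of foliations is a family whose oriented tangent plane fields vary continuously in the $C^0$ topology.

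\begin{theorem}\label{thm:main}
Let $\fol$ be a foliation of $Y$. If $Y$ is not diffeomorphic to $T^3$, then every path of foliations from $\fol$ to $\rev$ contains a foliation with a torus leaf.
\end{theorem}

The exception is necessary. Only countably many directions in $S^2$ are normal to a linear foliation of $T^3$ with compact leaves, and antipodal points in the complement of these directions can be joined by a path in that complement. For taut foliations, Theorem~\ref{thm:main} has the following consequences.

\begin{corollary}\label{cor:taut}
Suppose that $Y$ is a rational homology sphere, or that $Y$ contains no incompressible torus. Then no taut foliation $\fol$ of $Y$ can be joined to $\rev$ by a path of taut foliations. In particular, if $Y$ is an integer homology sphere, then the taut foliations in a homotopy class of oriented plane fields never form a nonempty path-connected space.
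\end{corollary}

\begin{corollary}\label{cor:hyperbolic}
Infinitely many closed hyperbolic three-manifolds carry two smooth taut foliations that are homotopic as oriented plane fields but not through taut foliations.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a statement about symplectic fillings. By an \emph{exact weak filling} we mean a compact connected four-manifold $X$ with an exact symplectic form $\omega$, together with a positive oriented contact structure $\xi$ on $\partial X$ such that $\omega|_\xi>0$. Liouville domains are examples, and their boundaries need not be connected \cite{McDuff,Mitsumatsu}. The \emph{conjugate} $\bar\xi$ is $\xi$ with its orientation reversed. Isotopies of contact structures are required to respect orientations.

\begin{theorem}\label{thm:filling}
Let $(X,\omega,\xi)$ be an exact weak filling. If $\xi$ is isotopic to $\bar\xi$, then $\partial X$ is connected.
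\end{theorem}

\begin{corollary}\label{cor:groups}
Let $(X,\omega,\xi)$ be an exact weak filling with $\xi$ isotopic to $\bar\xi$. Then the image of $\pi_1(\partial X)$ lies in no proper finite index subgroup of $\pi_1(X)$. In particular, $H_1(\partial X;\Z)\to H_1(X;\Z)$ is onto and $H_3(X;\Z)=0$.
\end{corollary}

\noindent The unit cotangent bundle of an oriented surface is isotopic to its conjugate by rotating the fibers. In that case the homology of exact fillings was determined using Calabi--Yau caps \cite{LMY,SV}. No cap is needed here.

The idea behind Theorem~\ref{thm:filling} comes from Hanselman, Kutluhan, and Lidman \cite{HKL}. They used Pin(2)-symmetry and a Gysin sequence to prove that reduced Floer homology has even dimension when its gradings separate it from the infinite tower. On the other hand, Lin \cite{Lin} showed that a taut foliation of a rational homology sphere produces a one-dimensional summand of reduced Floer homology, detected by the two contact structures approximating the foliation. If the foliation could be reversed, both contact structures would be invariant under conjugation, and one might expect a parity obstruction to apply to this summand. We find such an obstruction directly in the moduli spaces of Kronheimer and Mrowka \cite{KM}, with the Gysin sequence of a circle bundle over a torus in place of the Floer-theoretic one. Parity theorems for closed spin four-manifolds go back to Morgan and Szab\'o \cite{MS}; see also \cite{Bauer,Li}. Distinguishing $\xi$ from $\bar\xi$ by means of a filling with $c_1\neq0$ goes back to Lisca and Mati\'c \cite{LM}. The fillings that matter here have $c_1=0$, and the obstruction comes instead from having two boundary components.

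Section~\ref{sec:background} collects the results that we quote. Theorem~\ref{thm:filling} is proved in Section~\ref{sec:filling}, Theorem~\ref{thm:main} in Section~\ref{sec:main}, and the corollaries in Section~\ref{sec:corollaries}.

\section{Background}
\label{sec:background}

We begin with the monopole invariant of \cite[\S2]{KM}. Let $X$ be a compact, connected, oriented four-manifold with a positive oriented contact structure $\xi$ on its nonempty boundary. Form $X^+$ by attaching the cone $[1,\infty)\times\partial X$, with radial coordinate $r$. Choose a contact form $\theta$ for $\xi$ with $d\theta|_\xi>0$, and a complex structure $J$ on $\xi$ compatible with $d\theta$. These give the cone an almost K\"ahler structure
\[
g_0=dr^2+r^2\bigl(\theta^2+\tfrac12 d\theta(\cdot,J\cdot)\bigr),\qquad \omega_0=\tfrac12 d(r^2\theta).
\]
An element $\mfs\in\spinc(X,\xi)$ is the isomorphism class of a $\spinc$ structure $(W=W^+\oplus W^-,\rho)$ on $X^+$ together with an identification with the canonical $\spinc$ structure over the cone. Such an identification amounts to a unit section $\Phi_0$ of the $(-2i)$-eigenline of $\rho(\omega_0)$ in $W^+$. Over the cone there is a unique $\spinc$ connection $A_0$ with $D_{A_0}\Phi_0=0$.

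Extend $g_0$, $A_0$, and $\Phi_0$ over $X^+$. They may be modified freely on a compact set. The equations for $A=A_0+a$ and $\Phi=\Phi_0+\phi$ are
\begin{equation}\label{eq:SW}
\rho(F^+_{\hat A})-\{\Phi\otimes\Phi^*\}=\rho(F^+_{\hat A_0})-\{\Phi_0\otimes\Phi_0^*\}+\eta,\qquad D_A\Phi=0.
\end{equation}
Here $\hat A$ is the induced connection on $\det W^+$, and braces denote the traceless part. The perturbation $\eta$ lies in a Banach space $\N$ of exponentially decaying traceless Hermitian endomorphisms of $W^+$. The imaginary one-form $a$ and the spinor $\phi$ lie in $L^2_l$ for a fixed large $l$. The gauge group
\[
\G=\{u\colon X^+\to S^1 \mid u-1\in L^2_{l+1}\}
\]
acts freely, by $u(A,\Phi)=(A-u^{-1}du,u\Phi)$. Its elements tend to $1$ at infinity on every end. The moduli space is the set of solutions modulo $\G$.

\begin{proposition}[Kronheimer--Mrowka {\cite[Theorem 2.4 and \S3]{KM}}]\label{prop:analysis}
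Modulo gauge, the equations \eqref{eq:SW} are Fredholm, with an index $d(\mfs)$ that is unchanged under deformations of the data. At every solution their linearization in the variables $(a,\phi,\eta)$ is surjective. If the data $\theta,J,g_0,A_0,\Phi_0$, and $\eta$ vary in a compact family, then the union of the moduli spaces is compact.
\end{proposition}

\noindent The compactness estimates depend only on bounds for the geometry of the data, so the dimension of the family plays no role. See also \cite{MR} for uniform estimates and \cite{ME} for families of contact structures. When $d(\mfs)=0$, the invariant $\SW(\mfs)$ counts the points of the moduli space for generic $\eta$. Otherwise it is zero. We take it to have values in $\F=\Z/2\Z$. It is constant along paths of data, including those in which $\xi$ moves by an isotopy.

A symplectic form $\omega$ on $X$ with $\omega|_\xi>0$ determines an element $\mfs_\omega\in\spinc(X,\xi)$.

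\begin{theorem}[Kronheimer--Mrowka {\cite[Theorems 1.1 and 1.2]{KM}}]\label{thm:KM}
We have $\SW(\mfs_\omega)=1$. If $\SW(\mfs)\neq0$, then $\langle[\omega]\smile(\mfs-\mfs_\omega),[X,\partial X]\rangle\geq0$, with equality only for $\mfs=\mfs_\omega$.
\end{theorem}

\noindent In particular, for an exact weak filling there is exactly one element of $\spinc(X,\xi)$ with nonzero invariant.

Foliations are related to contact structures by the next theorem. Its first sentence is due to Eliashberg and Thurston \cite{ET}, and its second to Vogel \cite[Theorem 1.4]{Vogel}.

\begin{theorem}\label{thm:approx}
A foliation $\fol$ of $Y$ without sphere leaves is a $C^0$ limit of positive contact structures, and also of negative ones. If in addition $\fol$ has no torus leaf and is not a foliation by planes or by cylinders, then $T\fol$ has a $C^0$ neighborhood, in the space of oriented plane fields, in which all positive contact structures are isotopic and all negative contact structures are isotopic.
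\end{theorem}

We also need some classical facts, for which \cite{CC} is a general reference. An \emph{invariant measure} will always mean a nonzero holonomy-invariant transverse measure, finite on compact transversals.

\begin{proposition}\label{prop:classical}
Let $\fol$ be a foliation of $Y$.
\begin{enumerate}
\item Every exceptional minimal set of $\fol$ contains a leaf with contracting linear holonomy \cite{Sacksteder}.
\item If $\fol$ has no holonomy, then it is a $C^0$ limit of fibrations over the circle \cite[\S1.2]{ET}.
\item If $\fol$ is a foliation by planes or by cylinders, then $Y$ is $T^3$ or a parabolic torus bundle \cite{Rosenberg,Hector}.
\item If $\fol$ has no Reeb component and $\pi_1(Y)$ has polynomial growth, then $\fol$ has an invariant measure \cite{Plante}.
\item Invariant measures correspond to nonzero closed two-currents directed by the oriented plane field $T\fol$. If there are none, then some smooth exact two-form is positive on $T\fol$ \cite{Sullivan}.
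\end{enumerate}
\end{proposition}

\section{Proof of Theorem~\ref{thm:filling}}
\label{sec:filling}

Let $(X,\omega,\xi)$ be an exact weak filling with $\xi$ isotopic to $\bar\xi$. Suppose that $\partial X=Y_1\sqcup Y_2$ with both parts nonempty. We will show that $\SW(\mfs_\omega)$ is even, contrary to Theorem~\ref{thm:KM}. The plan is to run the isotopy on $Y_1$ and on $Y_2$ independently. After dividing by symmetries, this gives a family of moduli spaces over a torus. Integrating the connection along a line from one end to the other will lift this family to a circle bundle with nonzero Euler class.

Fix a metric $g_*$ on $X^+$ that is conical on the ends, and a $\spinc$ structure $(W,\rho)$ underlying $\mfs_\omega$ that is invariant under dilations of the cone. Any other metric $g$ is of the form $g_*(b\,\cdot,b\,\cdot)$ for a unique positive self-adjoint bundle map $b$, and we use $\rho\circ b$ as its Clifford multiplication. In this way the same bundle $W$ serves for all metrics. A $\spinc$ connection is then specified by a metric and a connection on $\det W^+$.

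An \emph{end datum} is a triple $\mathbf e=(\theta,J,\Phi_0)$ as in Section~\ref{sec:background}, for any positive contact form $\theta$ on $\partial X$, with $\Phi_0$ independent of $r$. Replacing $(\theta,J)$ by $(-\theta,-J)$ preserves $g_0$ and negates $\omega_0$. So if $j$ is a conjugate-linear isometry of $W$ that commutes with Clifford multiplication and is independent of $r$ on the cone, then
\[
j\mathbf e=(-\theta,-J,j\Phi_0)
\]
is again an end datum.

\begin{lemma}\label{lem:j}
There exist such an isometry $j$, with $j^2=-1$, and a smooth family of end data $\mathbf e(s)$, $s\in\R$, such that $\mathbf e(0)$ represents $\mfs_\omega$ and $\mathbf e(s+1)=j\mathbf e(s)$ for all $s$.
\end{lemma}

\begin{proof}
Let $\mathbf e(0)=(\theta,J,\Phi_0)$ represent $\mfs_\omega$. The space of choices of $(\theta,J)$ for a given oriented contact structure is contractible. Hence the isotopy from $\xi$ to $\bar\xi$ lifts to a path from $(\theta,J)$ to $(-\theta,-J)$. Transporting $\Phi_0$ in the corresponding family of eigenline bundles gives a path of end data $\mathbf e(s)$, $0\le s\le1$, ending at some $(-\theta,-J,\Phi_1)$. We take the path to be constant near its endpoints. The triple $(W,\rho,\Phi_1)$ represents an element $\mfs'\in\spinc(X,\bar\xi)$, and $\SW(\mfs')=1$ by deformation invariance.

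The conjugate bundle $\overline W$, with the same $\rho$ and the same section $\Phi_0$, represents another element $\bar\mfs\in\spinc(X,\bar\xi)$. Conjugation takes solutions of \eqref{eq:SW} to solutions, so $\SW(\bar\mfs)=1$ as well. Since $(X,-\omega,\bar\xi)$ is an exact weak filling, Theorem~\ref{thm:KM} gives $\bar\mfs=\mfs'$. An isomorphism between these two elements is a conjugate-linear isometry $j$ of $W$ that commutes with Clifford multiplication and satisfies $j\Phi_0=\Phi_1$ on the cone. This last condition makes $j$ independent of $r$ there.

At each point, $j$ is a unit complex multiple $cj_0$ of the standard quaternionic structure $j_0$ on spinors. Therefore $j^2=c\bar c\,j_0^2=-1$. Finally, $\mathbf e(1)=j\mathbf e(0)$, so the rule $\mathbf e(s+1)=j\mathbf e(s)$ extends the path smoothly to $\R$.
\end{proof}

For $p=(s,t)\in\R^2$, use the end datum $\mathbf e(s)$ on $Y_1$ and the end datum $\mathbf e(t)$ on $Y_2$. We extend these over $X^+$ by a fixed rule. Choose a cutoff function $\beta$ that vanishes near $X$ and equals $1$ for $r\geq2$. Choose also a $j$-invariant connection $B$ on $\det W^+$, which exists by averaging. Put
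\[
g_p=(1-\beta)g_*+\beta g_0,\qquad \hat A_p=B+\beta(\hat A_0-B),\qquad \Phi_p=\beta\Phi_0,
\]
and let $A_p$ be the $\spinc$ connection determined by $g_p$ and $\hat A_p$. We write configurations at $p$ as $(A_p+a,\Phi_p+\phi)$. Since the data on the cone are invariant under dilations, the Sobolev norms for different $p$ are equivalent.

Let $\Lambda\subset\R^2$ be the lattice with basis
\[
\lambda_1=(1,1),\qquad \lambda_2=(2,0).
\]
Translation by $\lambda_1$ applies $j$ to the data on all the ends. Thus it preserves $g_p$ and takes $(A_p,\Phi_p)$ to $(jA_pj^{-1},j\Phi_p)$. Since $j^2=-1$, translation by $\lambda_2$ negates $\Phi_p$ on the cone over $Y_1$ and changes nothing else. We use perturbations $\eta\colon\R^2\to\N$ satisfying
\begin{equation}\label{eq:eta}
\eta(p+\lambda_1)=j\eta(p)j^{-1},\qquad \eta(p+\lambda_2)=\eta(p).
\end{equation}
Let $\widetilde\M$ be the set of pairs consisting of a point $p\in\R^2$ and a $\G$-orbit of solutions for the data at $p$.

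Choose a smooth function $\chi\colon X^+\to[0,1]$ equal to $1$ on the cone over $Y_1$ and to $0$ on the cone over $Y_2$. Set $\kappa=e^{\pi i\chi}$. This gauge transformation is not in $\G$, although its square is.

\begin{lemma}\label{lem:family}
The maps
\begin{align*}
\lambda_1\cdot(p,a,\phi)&=(p+\lambda_1,\,-a,\,j\phi),\\
\lambda_2\cdot(p,a,\phi)&=(p+\lambda_2,\,a-\kappa^{-1}d\kappa,\,\kappa\phi)
\end{align*}
define a free action of $\Lambda$ on $\widetilde\M$. For generic $\eta$ satisfying \eqref{eq:eta}, the quotient $\M=\widetilde\M/\Lambda$ is a closed surface, and its projection to $T=\R^2/\Lambda$ has degree $\SW(\mfs_\omega)$ modulo two.
\end{lemma}

\begin{proof}
The first map applies $j$ to a configuration, and the second applies $\kappa$. By the description of the data above and by \eqref{eq:eta}, both take solutions to solutions. Both normalize $\G$, so they act on $\G$-orbits. As $j\kappa=\kappa^{-1}j$, their two compositions differ by $\kappa^2\in\G$. Hence they commute on $\widetilde\M$. The resulting action is free because it covers the translation action on $\R^2$.

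A perturbation satisfying \eqref{eq:eta} is a section of a flat bundle over $T$ with fiber $\N$, and its value at any one point can be prescribed arbitrarily. Proposition~\ref{prop:analysis} and the Sard--Smale theorem therefore show that, for generic $\eta$, the space $\widetilde\M$ is a manifold of dimension $d(\mfs_\omega)+2=2$. Applying the compactness statement over a closed fundamental domain for $\Lambda$ shows that $\M$ is compact. The fiber over a regular value of $\M\to T$ is a transversely cut out moduli space whose data are joined by a path to those at $p=0$. Its cardinality modulo two is thus $\SW(\mfs_\omega)$.
\end{proof}

The next step uses the connectedness of $X$ together with the decomposition of its boundary.

\begin{lemma}\label{lem:phase}
There is a continuous map $f\colon\widetilde\M\to S^1\subset\C$ such that
\[
f(\lambda_1\cdot x)=\overline{f(x)},\qquad f(\lambda_2\cdot x)=-f(x)
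\]
for all $x\in\widetilde\M$.
\end{lemma}

\begin{proof}
Choose a proper embedding of $\R\times D^3$ in $X^+$ that runs from the cone over $Y_2$ to the cone over $Y_1$. We require its intersection with each of these cones to be the cone over a three-ball, with the lines $\R\times\{z\}$ radial there. Let $\nu$ be the pullback of a three-form of integral one supported in the interior of $D^3$, extended by zero. On the cone we have $|\nu|=O(r^{-3})$, while the volume form grows like $r^3\,dr$. So $\nu\in L^2$, and
\[
f(p,a,\phi)=\exp\Bigl(\int_{X^+}a\wedge\nu\Bigr)
\]
is a continuous function on configurations with values in $S^1$.

Up to an overall sign, the exponent is the average over $z\in D^3$ of the integral of $a$ along $\R\times\{z\}$. An element $u\in\G$ tends to $1$ at both ends of these lines. The integral of $u^{-1}du$ along them is therefore an element of $2\pi i\Z$ independent of $z$, and so $f$ is $\G$-invariant. Replacing $a$ by $-a$ conjugates $f$. The integral of $\kappa^{-1}d\kappa=\pi i\,d\chi$ along each line is $\pi i$, so subtracting this form from $a$ negates $f$.
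\end{proof}

We can now finish the proof of Theorem~\ref{thm:filling}. Let $\Lambda$ act on $\C$ with $\lambda_1$ acting by conjugation and $\lambda_2$ by $-1$. This defines a real two-plane bundle $E=(\R^2\times\C)/\Lambda$ over $T$. By Lemma~\ref{lem:phase}, the projection $\M\to T$ factors through the unit circle bundle $S(E)$.

The real and imaginary axes split $E$ into two line bundles. If $x_1,x_2\in H^1(T;\F)$ are dual to $\lambda_1,\lambda_2$, then these line bundles have first Stiefel--Whitney classes $x_2$ and $x_1+x_2$. Hence
\[
w_2(E)=x_2(x_1+x_2)=x_1x_2\neq0.
\]
In the Gysin sequence
\[
H_2(S(E);\F)\longrightarrow H_2(T;\F)\xrightarrow{\ \frown\, w_2(E)\ }H_0(T;\F),
\]
the second map is an isomorphism, so the first is zero. It follows that $\M\to T$ has even degree. By Lemma~\ref{lem:family} we get $\SW(\mfs_\omega)=0$, which contradicts Theorem~\ref{thm:KM}. \qed

\section{Proof of Theorem~\ref{thm:main}}
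\label{sec:main}

We first apply Theorem~\ref{thm:filling} to a product, using the construction of Eliashberg and Thurston \cite{ET}.

\begin{proposition}\label{prop:pair}
Let $\xi_+$ and $\xi_-$ be a positive and a negative oriented contact structure on $Y$. If some exact two-form is positive on both, then at least one of $\xi_+$ and $\xi_-$ is not isotopic to its conjugate.
\end{proposition}

\begin{proof}
Call the two-form $\Omega$. It vanishes nowhere, so there is a one-form $\alpha$ with $\alpha\wedge\Omega>0$. On $[-1,1]\times Y$, with first coordinate $\tau$, consider the exact form $\omega=\Omega+\epsilon\,d(\tau\alpha)$. We have
\[
\omega^2=2\epsilon\,d\tau\wedge\alpha\wedge\Omega+O(\epsilon^2).
\]
For small $\epsilon>0$, the form $\omega$ is therefore symplectic, and it is positive on $\xi_\pm$ along $\{\pm1\}\times Y$. The boundary orientation on $\{-1\}\times Y$ is opposite to that of $Y$, so both contact structures are positive on the boundary. This is an exact weak filling with disconnected boundary, and Theorem~\ref{thm:filling} applies.
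\end{proof}

It remains to deal with invariant measures and with the exceptional foliations in Theorem~\ref{thm:approx}. An invariant measure $\mu$ has a class $[\mu]\in H^1(Y;\R)$, Poincar\'e dual to the associated two-current. Its value on a loop is the signed $\mu$-measure of that loop.

\begin{lemma}\label{lem:measure}
Suppose that $\fol$ has no compact leaf and has an invariant measure $\mu$. Then $[\mu]$ is not a real multiple of an integral class. If $e(\fol)$ is torsion, then $Y$ is a torus bundle with $b_1(Y)\geq2$.
\end{lemma}

\begin{proof}
A noncompact leaf meets some compact transversal infinitely often, so $\mu$ has no atoms. The support of $\mu$ contains a minimal set. This set is not exceptional: otherwise Proposition~\ref{prop:classical}(1) would give a holonomy contraction at a point of the support, and invariance would force an atom at that point. Since there are no compact leaves, the minimal set is all of $Y$. Thus every leaf is dense and $\mu$ has full support.

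If the periods of $[\mu]$ lay in $c\Z$ for some $c>0$, then measuring paths from a base point would define a continuous map $Y\to\R/c\Z$. This map would be constant on leaves and nonconstant on transversals, which is impossible when leaves are dense. This proves the first assertion, and it shows that $b_1(Y)\geq2$.

An increasing map of a transversal that fixes a point and preserves an atomless measure of full support is the identity. So $\fol$ has no holonomy. By Proposition~\ref{prop:classical}(2), the plane field $T\fol$ is homotopic to the tangent field of a fibration over the circle. If $e(\fol)$ is torsion, then the components of the fibers have Euler characteristic zero, and hence they are tori.
\end{proof}

Now suppose that $Y$ is not $T^3$, and that $\fol_s$, $0\le s\le1$, is a path of foliations without torus leaves from $\fol$ to $\rev$. The Euler class is constant along the path and $e(\rev)=-e(\fol)$, so it is torsion. Any compact leaf would then have Euler characteristic zero. Hence no $\fol_s$ has a compact leaf.

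\begin{lemma}\label{lem:exceptions}
No $\fol_s$ has an invariant measure, and no $\fol_s$ is a foliation by planes or by cylinders.
\end{lemma}

\begin{proof}
Suppose otherwise. A torus bundle with $b_1\geq2$ has unipotent monodromy. So by Lemma~\ref{lem:measure} or Proposition~\ref{prop:classical}(3), the group $\pi_1(Y)$ is virtually nilpotent and has polynomial growth. By Proposition~\ref{prop:classical}(4), every $\fol_s$ has an invariant measure. Lemma~\ref{lem:measure} shows that $Y$ is a torus bundle with $b_1(Y)\geq2$, and since $Y$ is not $T^3$ we have $b_1(Y)=2$.

For each $s$, the classes of invariant measures of $\fol_s$ form a nonempty convex cone $R_s$ in $H^1(Y;\R)\cong\R^2$. By Lemma~\ref{lem:measure}, this cone contains neither zero nor a rational ray. It is therefore a single irrational ray.

We claim that $R_s$ depends continuously on $s$. Let $s_n\to s$, and fix a two-form that is positive on $T\fol_s$. For large $n$, choose a closed current directed by $T\fol_{s_n}$ and normalized to have value one on this form. These currents have bounded mass. Every subsequence therefore has a further subsequence converging weakly to a nonzero closed current directed by $T\fol_s$. By Proposition~\ref{prop:classical}(5), the class of the limit lies in $R_s$, which proves the claim.

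Reversing the orientation of a foliation negates its directed currents, so $R_1=-R_0$. But a continuous path of rays in $\R^2$ from a ray to its opposite passes through a rational ray. This is a contradiction.
\end{proof}

By Lemma~\ref{lem:exceptions}, both parts of Theorem~\ref{thm:approx} apply to every $\fol_s$. Let $[\xi_\pm(s)]$ be the isotopy classes of the positive and negative contact structures sufficiently close to $T\fol_s$, and let $U_s$ be an open neighborhood as in that theorem. For $s'$ near $s$ we have $T\fol_{s'}\in U_s$, so $U_s\cap U_{s'}$ contains contact structures of both signs. Hence $[\xi_\pm(s)]$ is locally constant in $s$, and therefore constant.

Choose contact structures $\xi_\pm$ very close to $T\fol$. Their conjugates are equally close to $T\rev$. Thus $\xi_+$ is isotopic to $\bar\xi_+$ and $\xi_-$ is isotopic to $\bar\xi_-$. On the other hand, Lemma~\ref{lem:exceptions} and Proposition~\ref{prop:classical}(5) provide an exact two-form that is positive on $T\fol$. It is positive on $\xi_\pm$ once these are close enough to $T\fol$. This contradicts Proposition~\ref{prop:pair} and proves Theorem~\ref{thm:main}. \qed

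\section{Proofs of the corollaries}
\label{sec:corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:taut}]
A torus leaf of a taut foliation is incompressible by Novikov's theorem. It is also nonzero in rational homology, since it meets a closed transversal and all intersections have the same sign. Under either hypothesis, then, $Y$ is not $T^3$ and no taut foliation of $Y$ has a torus leaf. The first assertion follows from Theorem~\ref{thm:main}. On an integer homology sphere we have $e(\fol)=0$, so $\fol$ and $\rev$ lie in the same homotopy class of oriented plane fields. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyperbolic}]
By Corollary~\ref{cor:taut}, it suffices to find infinitely many hyperbolic manifolds carrying smooth taut foliations with zero Euler class.

Let $Y_0$ be the unit tangent bundle of the hyperbolic $(2,3,7)$ triangle orbifold, which is an integer homology sphere. The weak stable foliation $\fol_0$ of the geodesic flow is smooth and has no compact leaves. The flow has a closed orbit whose complement is a once-punctured torus bundle with Anosov monodromy \cite{Dehornoy}, and this complement is hyperbolic. The orbit lies in a leaf of $\fol_0$ and has nontrivial linear holonomy, so it is isotopic to a closed transversal $K$.

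Let $Y_n$ be the $n$-fold cyclic cover of $Y_0$ branched along $K$, and let $\widetilde K$ be the preimage of $K$. By the hyperbolic Dehn surgery theorem \cite{Thurston}, $Y_n$ is hyperbolic for large $n$, and its volume tends to infinity with $n$. Near $K$, the foliation $\fol_0$ consists of meridian disks, so it lifts to a smooth foliation $\fol_n$ of $Y_n$. This foliation has no compact leaves and is therefore taut.

The generator of the flow is a nowhere zero section of $T\fol_0$. It lifts to a nowhere zero section of $T\fol_n$ away from $\widetilde K$, with index $1-n$ on the meridian disks of $\widetilde K$. Thus $e(\fol_n)$ is Poincar\'e dual to $\pm(n-1)[\widetilde K]$. A Seifert surface for $K$ lifts to one for $\widetilde K$, so $e(\fol_n)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
By Theorem~\ref{thm:filling}, $\partial X$ is connected. Suppose that the image of $\pi_1(\partial X)$ lies in a subgroup of finite index $n>1$. The corresponding connected $n$-fold cover of $X$ has a boundary component that covers $\partial X$ once, so its boundary is disconnected. The form $\omega$ and the path of contact structures from $\xi$ to $\bar\xi$ both lift to this cover, contradicting Theorem~\ref{thm:filling}.

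It follows that the finitely generated abelian group $H_1(X,\partial X;\Z)$ has no nontrivial finite quotient, and so it vanishes. Then $H_3(X;\Z)\cong H^1(X,\partial X;\Z)=0$.
\end{proof}

\begin{remark}
Exactness cannot be dropped from Theorem~\ref{thm:filling}. On $T^3$, the contact structures $\ker\bigl(dz+\epsilon(\cos z\,dx\pm\sin z\,dy)\bigr)$ are both isotopic to their conjugates, and together they are weakly filled by $[-1,1]\times T^3$. The step of our argument that fails is the equality $\bar\mfs=\mfs'$ in Lemma~\ref{lem:j}.

The $C^2$ hypothesis in Theorem~\ref{thm:main} enters through Theorem~\ref{thm:approx} and Proposition~\ref{prop:classical}, and we do not know whether it can be removed. Proposition~\ref{prop:pair} involves no such hypothesis. Finally, our method concerns orientations. It does not produce disconnected spaces of \emph{unoriented} taut foliations, which Bowden \cite{Bowden} obtains on certain Seifert fibered manifolds.
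\end{remark}

\end{document}
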